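\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{{\rm e}}
\renewcommand{\i}{{\rm i}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inp}[1]{\langle #1\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\amax}{a_{\max}}
\newcommand{\amin}{a_{\min}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\title[Directional decay of $N$-body eigenfunctions]{Directional decay of eigenfunctions of $N$-body Schr\"odinger operators}
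\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an anisotropic Froese--Herbst theorem. For any exponentially decaying eigenfunction of an $N$-body Schr\"odinger operator, the convex set of admissible exponents is bounded by cylinders whose radii are given by eigenvalues of subsystems. Excited states, embedded states and Coulomb interactions are included. For atoms and molecules we find the form of this set explicitly, and for three bodies we compute the decay rate in every direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Let $X$ be a finite dimensional Euclidean space with unit sphere $\Sp$. Let $\{X^a\}_{a\in\mathcal A}$ be a finite family of distinct subspaces, closed under sums and containing $X^{\amin}=\{0\}$ and $X^{\amax}=X$. We write $a\le b$ if $X^a\subset X^b$, put $X_a=(X^a)^\perp$, and split $x=x^a+x_a$ accordingly. With $p=-\i\nabla$, the $N$-body operator and its subsystem operators are
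\[
H=p^2+V=p^2+\sum_{b\neq\amin}V_b(x^b),\qquad H^a=(p^a)^2+\sum_{\amin\ne b\le a}V_b(x^b),
\]
acting on $L^2(X)$ and $L^2(X^a)$. By convention $H^{\amin}=0$ on $\C$.

Throughout we assume
\begin{equation}\label{eq:dim}
\dim X^b-\dim X^a\ge2\quad\text{whenever }a<b,
\end{equation}
which holds for particles moving in $\R^\nu$, $\nu\geq2$. We also assume that $V_b=V_b^1+V_b^2$ with real terms, where $V_b^1\in C^1$ tends to zero at infinity, $V_b^2:H^1(X^b)\to L^2(X^b)$ is bounded, and for some $\epsilon\in(0,1/6]$
\begin{equation}\label{eq:pot}
\nabla V_b^1(y)=O(|y|^{-1-2\epsilon}),\qquad V_b^2(y)=O(|y|^{-1/2-2\epsilon})\qquad\text{as }|y|\to\infty.
\end{equation}
Coulomb potentials in $\R^3$ qualify, by Hardy's inequality.

Suppose $(H-E)\psi=0$, $0\neq\psi\in L^2$. As in \cite{HS1,HS2} we measure the decay of $\psi$ by the \emph{critical decay rate}, the \emph{set of exponents} and the \emph{local decay rate},
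\begin{align*}
\sigma_{\rm c}&=\sup\{\sigma\ge0\,|\,\e^{\sigma|x|}\psi\in L^2\},\\
\Omega=\Omega(\psi)&=\operatorname{int}\{\eta\in X\,|\,\e^{\eta\cdot x}\psi\in L^2\},\\
\rho(\theta)=\rho_\psi(\theta)&=\sup\{\sigma\in\R\,|\,\e^{\sigma|x|}\psi\in L^2(\mathcal C)\text{ for an open cone }\mathcal C\ni\theta\},\quad\theta\in\Sp.
\end{align*}
We extend $\rho$ to be homogeneous of degree one. The set $\Omega$ is convex.

The number $\sigma_{\rm c}$ is well understood. Under the hypotheses of Mourre theory, Froese and Herbst \cite{FH1} proved that $\sigma_{\rm c}^2+E$ is a threshold or $+\infty$, and matching lower bounds for spherical averages are in \cite{FH2}. Much less is known about $\Omega$ and $\rho$. For $E$ below the essential spectrum, the bounds of Deift, Hunziker, Simon and Vock \cite{DHSV} and of Agmon \cite{Ag} give
\begin{equation}\label{eq:DHSV}
\Omega\supset\{\eta\,|\,|\eta_a|^2<\inf\sigma(H^a)-E\text{ for all }a\ne\amax\},
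\end{equation}
and they bound $\rho$ from below by the Agmon distance. Carmona and Simon \cite{CS} showed that the latter bound is exact for positive ground states. It is not exact for general eigenfunctions. For these, see \cite{FH3} on equations in a planar sector and \cite{Go} on spherically averaged atomic densities.

Herbst and Skibsted \cite{HS1,HS2} studied operators $Q(p)+V(x)$ with $V$ decaying in \emph{all} directions, taking the $N$-body problem as their model. They found algebraic equations for $\sigma_{\rm c}$ and for the points of $\partial\Omega$. Here we find the equations for $\partial\Omega$ in the $N$-body problem itself. We know of no earlier result of this kind for general $N$-body eigenfunctions.

\begin{defn*}
A point $\eta\in X$ is \emph{generic} if $\eta^a\neq\eta^b$ whenever $a<b$. The set of non-generic points is denoted by $\Z$.
\end{defn*}

By \eqref{eq:dim}, $\Z$ is a finite union of subspaces of codimension at least two. Hence the generic points are dense, and of full measure, in the boundary of any open convex set.

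\subsection{Results}
In Theorems \ref{thm:main}--\ref{thm:three} we assume $(H-E)\psi=0$, $0\ne\psi\in L^2$ and $\sigma_{\rm c}>0$.

\begin{thm}\label{thm:main}
We have $E<0$ and $\Omega\subset\{|\eta|^2<-E\}$. For every generic $\eta\in\partial\Omega$ there exist $a\neq\amax$ and an eigenvalue $\tau$ of $H^a$ such that
\begin{subequations}
\begin{gather}
|\eta_a|^2+E=\tau,\label{eq:main1}\\
\theta=\eta_a/|\eta_a|\text{ is an outer normal to $\Omega$ at $\eta$, and }\rho(\theta)=\sqrt{\tau-E}.\label{eq:main2}
\end{gather}
\end{subequations}
On a compact set of generic points finitely many pairs $(a,\tau)$ suffice.
\end{thm}

So $\partial\Omega$ is built from cylinders like those in \eqref{eq:DHSV}, except that any eigenvalue of a subsystem may replace the bottom of its spectrum. The corresponding lower bounds hold on every large shell $A_R=\{R<|x|<R+1\}$:

\begin{thm}\label{thm:lower}
For every $\eta\in\partial\Omega$
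\[
\lim_{R\to\infty}R^{-1}\ln\|\e^{\eta\cdot x}\psi\|_{L^2(A_R)}=0.
\]
If $\Omega$ has only one outer normal $\theta$ at $\eta$, then $A_R$ may be replaced by $A_R\cap\mathcal C$ for any open cone $\mathcal C\ni\theta$.
\end{thm}

For an atom or a molecule with fixed nuclei,
\[
H_N=\sum_{i=1}^N\Big(p_i^2-\sum_{k}\frac{Z_k}{|x_i-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\quad\text{on }L^2(\R^{3N}),\qquad H_0=0,
\]
the whole set $\Omega$ is described by finitely many energies of ions.

\begin{thm}\label{thm:mol}
Let $H=H_N$. There are a family $\mathcal J$ of non-empty subsets of $\{1,\dots,N\}$ and, for each $J\in\mathcal J$, an eigenvalue $\tau_J>E$ of $H_{N-|J|}$, such that
\[
\Omega=\Big\{\eta\in\R^{3N}\,\Big|\,\sum_{i\in J}|\eta_i|^2<\tau_J-E\text{ for all }J\in\mathcal J\Big\}.
\]
\end{thm}

The set $\Omega$ only determines the convex envelope of $\rho$. For three bodies we can compute $\rho$ itself. Here $X=\R^2\otimes\R^\nu$, $\nu\ge2$, and the non-trivial subspaces are $X_a=\ell_a\otimes\R^\nu$ for three distinct lines $\ell_1,\ell_2,\ell_3\subset\R^2$. This covers three particles with the centre of mass removed, as well as $H_2$. For $E<\tau\le0$ put
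\[
h_{a,\tau}(x)=\begin{cases}\sqrt{\tau-E}\,|x_a|+\sqrt{-\tau}\,|x^a|&\text{if }\sqrt{\tau-E}\,|x^a|\le\sqrt{-\tau}\,|x_a|,\\ \sqrt{-E}\,|x|&\text{otherwise.}\end{cases}
\]

\begin{thm}\label{thm:three}
In the three-body case there are $\tau_1,\tau_2,\tau_3\in(E,0]$, each $\tau_a$ being $0$ or an eigenvalue of $H^a$, such that
\[
\rho(\theta)=\min_{a=1,2,3}h_{a,\tau_a}(\theta)\quad\text{for all }\theta\in\Sp.
\]
\end{thm}

The right-hand side is the Agmon distance computed with the numbers $\tau_a$ in place of the lowest thresholds. Thus the decay rate which \cite{CS} found for the ground state has an exact counterpart for excited and embedded states, in particular for those of helium.

\begin{remarks}
\begin{enumerate}[1),leftmargin=*]
\item The hypothesis $\sigma_{\rm c}>0$ holds for isolated eigenvalues \cite{CT}. Under the conditions of \cite{FH1}, which include Coulomb systems, it holds for all non-threshold eigenvalues. We make no other use of these papers.
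\item Let generic points of $\partial\Omega$ tend to a point of $\partial\Omega$ closest to $0$. Theorem \ref{thm:main} then shows that $\sigma_{\rm c}^2+E$ lies in the closure of the set of eigenvalues of proper subsystems. For $\sigma_{\rm c}>0$ this is the Froese--Herbst theorem, obtained here for rough potentials that decay too slowly for a Mourre estimate.
\item Theorems \ref{thm:mol} and \ref{thm:three} extend to states with spin. One applies them to each component and takes the intersection, or the minimum.
\item We do not decide which eigenvalues $\tau$ occur for a given $\psi$. For four or more bodies we do not compute $\rho$ in all directions. Particles on a line are excluded by \eqref{eq:dim}.
\end{enumerate}
\end{remarks}

\subsection{Example, independent particles}
Let $H=(p_1^2+v(x_1))+(p_2^2+v(x_2))$ with $v\in C_{\rm c}^\infty(\R^3)$ real and radial. Let $u_1,u_2$ be radial eigenfunctions of $p^2+v$ with eigenvalues $-\beta^2<-\alpha^2$, where $\beta>\alpha>0$. For $\psi=u_1\otimes u_2$ we have $\Omega=\{|\eta_1|<\beta,\ |\eta_2|<\alpha\}$. The two faces correspond to $\tau=-\alpha^2$ and $\tau=-\beta^2$, neither of which need be the lowest threshold. For $\psi=u_1\otimes u_2-u_2\otimes u_1$ we have $\Omega=\{|\eta_1|<\alpha,\ |\eta_2|<\alpha\}$, while
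\[
\rho(x)=\min\big(\alpha|x_1|+\beta|x_2|,\ \beta|x_1|+\alpha|x_2|\big)
\]
is not convex.

\subsection{Notation and elliptic estimates}
We write $\inp x=(1+|x|^2)^{1/2}$, $n=\#\mathcal A$, $B_R=B(0,R)$ and $\|\cdot\|_U=\|\cdot\|_{L^2(U)}$. The compactly supported elements of $H^2$ form the space $H^2_{\rm c}$. For $\theta\in\Sp$ let $a(\theta)$ be the largest $a$ with $\theta\in X_a$. Then $a(\theta)\ne\amax$, and $\theta^b=0$ exactly when $b\le a(\theta)$. We put $H_a=H^a+p_a^2$, so that $H-H_a=\sum_{b\not\le a}V_b$.

The definitions of $\Omega(\psi)$ and $\rho_\psi$ make sense for any $\psi\in L^2_{\rm loc}$, and $\rho_\psi:\Sp\to[-\infty,\infty]$ is lower semicontinuous. Suppose $k$ is continuous and homogeneous of degree one, and $k<\rho_\psi$ on a closed set $\Gamma\subset\Sp$. By compactness $\e^{k+c|x|}\psi$ is then square integrable over the cone spanned by $\Gamma$, for some $c>0$. In particular
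\[
\Omega(\psi)=\{\eta\,|\,\eta\cdot\theta<\rho_\psi(\theta)\text{ for all }\theta\in\Sp\}.
\]

Since $V:H^1\to L^2$ is bounded, interior regularity gives for each $r>0$
\begin{equation}\label{eq:reg}
\|w\|_{H^2(B(x,r))}\le C\big(\|(H-z)w\|_{B(x,2r)}+\|w\|_{B(x,2r)}\big),
\end{equation}
uniformly in $x$ and in bounded $z\in\C$. Let $f$ be real with $|\nabla f|\le M$, and let $U'$ be the $r$-neighbourhood of a set $U$. Summing \eqref{eq:reg} over small balls gives
\begin{equation}\label{eq:grad}
\|\e^f\nabla w\|_U\le C_{M,r}\big(\|\e^f(H-z)w\|_{U'}+\|\e^fw\|_{U'}\big).
\end{equation}
For $w\in H^2_{\rm c}$ and $u=\e^fw$ we have the usual identity
\begin{equation}\label{eq:agmon}
\Re\inp{u,\e^f(H-z)w}=\|\nabla u\|^2+\inp{u,(V-|\nabla f|^2-\Re z)u}.
\end{equation}
It implies
\begin{equation}\label{eq:neg}
\|\e^fw\|\le\|\e^f(H-z)w\|\quad\text{if }\Re z\le-C_M.
\end{equation}

\subsubsection{Convex weights}
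The function $\phi(y)=\inp y-\inp y^{1-\epsilon}$ is, up to a constant, the distorted distance used in \cite{RT,HS1}. It satisfies $\phi(0)=0$, $|\nabla\phi|\le1$ and $\phi''\ge\epsilon(1-\epsilon)\inp y^{-1-\epsilon}$. For $t\ge1$ put
\[
\phi_t(y)=\tfrac12\big(\phi(y)+t\phi(y/t)\big),\qquad m_t(y)^2=\tfrac12\big(\inp y^{-1-\epsilon}+t^{-1}\inp{y/t}^{-1-\epsilon}\big).
\]
Uniformly in $t$ we have $|\nabla\phi_t|\le1$ and
\begin{equation}\label{eq:phi}
\tfrac14|y|-C\le\phi_t\le|y|,\qquad\phi_t''\ge c\,m_t^2,\qquad|\partial^\alpha\phi_t|\le C\inp y^{1-|\alpha|}\quad(|\alpha|=2,3).
\end{equation}
The function $m_t$ decreases with $|y|$, and $|\nabla\ln m_t|\le C\inp y^{-1}$. Moreover
\begin{equation}\label{eq:m}
c\inp y^{-(1+\epsilon)/2}\le m_t(y)\le\inp y^{-1/2},\qquad m_t(y)\ge ct^{-1/2}\ \text{ for }|y|\le2t.
\end{equation}
Our weights are
\[
g=\eta\cdot x+\delta G_t(x),\qquad G_t(x)=\sum_b\phi_t(x^b).
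\]
The analogue of $G_t$ for $H^a$ is $G^a_t=\sum_{b\le a}\phi_t(x^b)$.

\section{Ideas of proof of Theorem \ref{thm:main}}

Near a direction $\theta$ with $a(\theta)=a$ the operator $H$ is close to $H^a+p_a^2$. On an eigenspace of $H^a$ the latter has the symbol $Q(\xi)=\xi^2+\tau$, $\xi\in X_a$. For this symbol the equations of \cite{HS1,HS2} read
\[
\zeta^2+\tau=E,\qquad\zeta\in\C\theta,\qquad\Im\zeta=\eta_a,
\]
and they give \eqref{eq:main1}. The difficulty is to justify the reduction to eigenspaces. Conjugation by $\e^{\eta\cdot x}$ makes $H^a$ non-self-adjoint and in general non-Fredholm. The commutator used in \cite{HS1} now contains $\eta\cdot\nabla V$, which has no sign and does not decay.

We therefore argue by induction over subsystems, and the inductive statement is a weighted estimate for all \emph{complex} spectral parameters $z$. It says that $H^a-z$ has a left inverse with at most simple poles, located at true eigenvalues of $H^a$. After a Fourier--Laplace transform in $x_a$, a simple pole costs only a factor $|x|^{1/2}$, or slightly more, if the weight is convex in a suitable direction. By \eqref{eq:pot} this loss is affordable. The outcome is a Carleman estimate for $H$.

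Next we slide the small convex body $\eta+\delta\sum_b\{\xi\in X^b\,|\,|\xi|\le1\}$ inside $\Omega$ until it touches $\partial\Omega$. If the normal at the contact lies in $X_a$, the body is flat along $X^a$, and this confines $x^a$ as the inductive estimate requires. (Convex functions adapted to the cluster structure go back to Yafaev \cite{Ya}.) Unless the equations above hold, a local Carleman estimate improves the decay at the contact, which is absurd.

Finally, the resulting description of the normals forces $0\in\Omega$, even if $z$ is complex and we only know that $\Omega\neq\emptyset$. Self-adjointness then shows that the poles for $H$ are real and simple, and this closes the induction.

\section{Elaboration on Carleman estimates}\label{sec:carleman}

For a compact set $\K$ of generic points, let $\F(\K)$ be the set of eigenvalues of $H$ which have an eigenfunction $u$ with $\Omega(u)\cap\K\ne\emptyset$. Put $\d(z,\F)=\min(1,\dist(z,\F))$.

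\begin{prop}\label{prop:ind}
The set $\F(\K)$ has no accumulation point in $\R$. There is $\delta_0(\K)>0$ such that for $0<\delta\le\delta_0(\K)$ and compact $D\subset\C$ there are $C,R$ with
\begin{subequations}
\begin{align}
\|\min(m_t,\lambda)\e^gw\|&\le C\|\e^g(H-z)w\|+C\lambda\|w\|_{B_R},\label{eq:A}\\
\d(z,\F(\K))\,\|w\|_{B_R}&\le C\|\e^g(H-z)w\|,\label{eq:B}
\end{align}
\end{subequations}
for all $\eta\in\K$, $z\in D$, $t\ge1$, $0<\lambda\le1$ and $w\in H^2_{\rm c}$.
\end{prop}

Using cut-offs $\chi(x/j)$, $j\to\infty$, and \eqref{eq:grad}, estimates of this form extend to all $w\in H^2_{\rm loc}$ for which $w$ and $(H-z)w$, multiplied by the exponential weight, are in $L^2$.

We prove the proposition by induction on $\dim X$. For $X=\{0\}$ it is trivial, with $\F=\{0\}$. \emph{In Sections \ref{sec:carleman}--\ref{sec:close} we assume that it holds for every $H^a$ with $a\neq\amax$.} The projection $\K^a$ of $\K$ on $X^a$ consists of points which are generic for $H^a$. We write $\F^a(\K)$ for the set $\F(\K^a)$ associated with $H^a$, and $\delta^*(\K)$ for the least of the numbers $\delta_0(\K^a)$, $a\ne\amax$.

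\subsection{Bounds for $H_a$ in a ball}

\begin{lemma}\label{lem:ball}
Let $a\ne\amax$ and $0<\delta\le\delta^*(\K)$. Let $\K_1\subset\K$ and $D\subset\C$ be compact, and let $\pi$ be the orthogonal projection onto a subspace $Y\subset X_a$. Suppose that
\begin{equation}\label{eq:N}
\pi\zeta\neq0\quad\text{whenever }\zeta\in X_a+\i(\K_1)_a,\ z\in D\text{ and }z-\zeta^2\in\F^a(\K).
\end{equation}
Then there are $C,\lambda_0>0$ with the following property. Let $t\ge1$ and $0<\lambda\le\lambda_0$, and suppose $m_t(x^a)\ge\lambda$ on a ball $B(x_0,L)$. Let $h$ be a real polynomial of degree at most two, with $h''\ge\lambda^2\pi$ and with $\nabla h\in\K_1$ on $B(x_0,2L)$. Then for $f=\delta G^a_t+h$, $z\in D$ and $w\in H^2_{\rm c}$ supported in $B(x_0,L)$,
\[
\lambda\|\e^fw\|\le C\|\e^f(H_a-z)w\|.
\]
\end{lemma}

This is an operator-valued inequality of Tr\`eves' type \cite{Tr}. Step I below is the classical division argument by mean values over circles. For the passage from linear to convex weights in Step II, compare \cite{Wo}.

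\begin{proof}
\emph{Step I.} We show that for $\eta\in\K_1$ and $x_1\in X$
\begin{equation}\label{eq:lin}
\lambda\|\e^{\delta G_t^a+\eta\cdot x}w\|\le C\|\e^{\delta G_t^a+\eta\cdot x+\lambda|\pi(x-x_1)|}(H_a-z)w\|.
\end{equation}
After a translation along $X_a$ we may assume $\pi x_1=0$. Put $\F=\F^a(\K)$ and $\gamma=\eta^a\cdot x^a+\delta G^a_t$. The transform
\[
\hat w(\zeta)=\int_{X_a}\e^{-\i\zeta\cdot x_a}w\,\d x_a
\]
is an entire function of $\zeta\in X_a+\i X_a$ with values in $H^2(X^a)$. Let
\[
u(\zeta)=\|\hat w(\zeta)\|_{B_R},\qquad v(\zeta)=\|\e^\gamma(H^a+\zeta^2-z)\hat w(\zeta)\|,
\]
with norms taken on $X^a$ and $R$ as in Proposition \ref{prop:ind} for $H^a$. Fix an orthonormal basis of $Y$. We claim that for $\zeta=\xi+\i\eta_a$, $\xi\in X_a$,
\begin{equation}\label{eq:fibre}
\lambda^2\|\e^\gamma\hat w(\zeta)\|^2\le Cv(\zeta)^2+C\sum_e\int_0^{2\pi}v(\zeta+\lambda\e^{\i\varphi}e)^2\,\d\varphi,
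\end{equation}
where $e$ runs through the basis.

For $|\xi|\ge M$ with $M$ large this follows from \eqref{eq:neg} for $H^a$. For $|\xi|\le M$ the spectral parameter $z-\zeta^2$ stays in a compact set, and \eqref{eq:A} for $H^a$ gives
\[
\lambda\|\e^\gamma\hat w(\zeta)\|\le Cv(\zeta)+C\lambda u(\zeta).
\]
By \eqref{eq:N} and compactness there is $c>0$ such that $\d(z-\zeta^2,\F)<c$ implies $|e\cdot\zeta|\ge c$ for some basis vector $e$. If $\d(z-\zeta^2,\F)\ge c\lambda$, then $\lambda u(\zeta)\le Cv(\zeta)$ by \eqref{eq:B}. Otherwise $|z-\zeta^2-\tau|<c\lambda$ for some $\tau\in\F$. Then for $|s|=\lambda\le\lambda_0$
\[
c\lambda/2\le2c\lambda-\lambda^2-c\lambda\le|z-(\zeta+se)^2-\tau|\le C\lambda.
\]
Since $\F$ has no accumulation point, $\d(z-(\zeta+se)^2,\F)\ge c\lambda/2$ if $\lambda_0$ is small. So \eqref{eq:B} gives $\lambda u\le Cv$ on the circle $\{\zeta+se\,|\,|s|=\lambda\}$. As $u^2$ is subharmonic in $s$, the number $u(\zeta)^2$ is at most its mean over this circle. This proves \eqref{eq:fibre}.

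Integrate \eqref{eq:fibre} in $\xi$ and use Plancherel's theorem. The shift by $se$ multiplies the weight by $\e^{(\Im s)e\cdot x}\le\e^{\lambda|\pi x|}$, and \eqref{eq:lin} follows.

\emph{Step II.} Let $q(y)=\frac12y\cdot h''y$. For $x_1\in B(x_0,2L)$ the function $h(x)-q(x-x_1)$ is affine in $x$, with gradient $\nabla h(x_1)\in\K_1$. Also $\lambda|\pi y|\le1+\frac12q(y)$. Hence \eqref{eq:lin} gives
\[
\lambda^2\int\e^{2f(x)-2q(x-x_1)}|w|^2\,\d x\le C\int\e^{2f(x)-q(x-x_1)}|(H_a-z)w|^2\,\d x.
\]
We integrate this over $x_1\in B(x_0,2L)$. Put $I=\int_{B_L}\e^{-2q}$. For $x\in B(x_0,L)$ the $x_1$-integral on the left is at least $I$. The one on the right is at most
\[
\int_{B_{3L}}\e^{-q}=3^{\dim X}\int_{B_L}\e^{-9q}\le3^{\dim X}I.\qedhere
\]
\end{proof}

\subsection{Proof of \eqref{eq:A} for $H$}
Choose $s>0$ such that the closed $2s$-neighbourhood $\K'$ of $\K$ consists of generic points, and put $\delta_0(\K)=\min(s/n,\delta^*(\K'))$. We use Lemma \ref{lem:ball} with both compact sets equal to $\K'$, with $Y=X_a$, and with $D$ replaced by its closed unit neighbourhood. Condition \eqref{eq:N} holds because $\eta_a\ne0$ for generic $\eta$.

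By compactness of $\Sp$ there is $c>0$ such that every $x_0\ne0$ admits an $a\neq\amax$ with $|x_0^b|\ge c|x_0|$ for all $b\not\le a$. (Near the direction $\theta$ take $a=a(\theta)$.) Let $r=|x_0|$ be large and put $L=r^{1/2+\epsilon}$. Let $h$ be the second order Taylor polynomial at $x_0$ of
\[
g-\delta G^a_t=\eta\cdot x+\delta\sum_{b\not\le a}\phi_t(x^b).
\]
By \eqref{eq:phi} we have on $B(x_0,2L)$
\[
|g-\delta G^a_t-h|\le CL^3r^{-2}\le C,\qquad|\nabla h-\eta|\le n\delta+CL/r\le2s.
\]
The term $b=\amax$ gives $h''\ge c\delta\,m_t(x_0)^2$. On the same ball $m_t(x^a)\ge m_t(x)\ge c\,m_t(x_0)$. Also, by \eqref{eq:pot},
\[
H-H_a=c_0+O(r^{-1/2-\epsilon}),\qquad c_0=\sum_{b\not\le a}V^1_b(x_0^b)=o(1).
\]
Apply the lemma at the spectral parameter $z-c_0$, with its parameter $\lambda$ a small multiple of $m_t(x_0)$. For $w$ supported in $B(x_0,L)$ we obtain
\begin{equation}\label{eq:box}
m_t(x_0)\|\e^gw\|\le C\|\e^g(H-z)w\|+Cr^{-1/2-\epsilon}\|\e^gw\|.
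\end{equation}

Cover $\{|x|\ge R_1\}$, $R_1$ large, by such balls $B(x_j,L_j)$ with bounded overlap. Take $\chi_j\in C_{\rm c}^\infty(B(x_j,L_j))$ with $\partial^\alpha\chi_j=O(L_j^{-|\alpha|})$ and with $\sum\chi_j^2=1$ for $|x|\geq R_1$. For $0<\lambda\le1$ the function $\varpi=\min(1,\lambda/m_t)$ satisfies $|\nabla\ln\varpi|\le C\inp x^{-1}$, and $m_t\varpi=\min(m_t,\lambda)$. Apply \eqref{eq:box} to $\chi_jw$, multiply by $\varpi(x_j)$, square and sum. This yields
\[
\|m_t\varpi\e^gw\|_{\{|x|\ge R_1\}}\le C\|\e^g(H-z)w\|+C\|\inp x^{-1/2-\epsilon}\varpi\e^g(|w|+|\nabla w|)\|.
\]
By \eqref{eq:grad} we may delete $\nabla w$ on the right. By \eqref{eq:m}, $\inp x^{-1/2-\epsilon}\le C\inp x^{-\epsilon/2}m_t$. So for large $R\geq R_1$ the part of the last term coming from $|x|>R$ is absorbed on the left. On $B_R$ we have $m_t\varpi\e^g\le C\lambda$. This proves \eqref{eq:A}.

\section{Elaboration on contact points}\label{sec:contact}

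\subsection{Improving the decay in one direction}

\begin{lemma}\label{lem:touch}
Let $\K$ be a compact set of generic points, $0<\delta\le\delta^*(\K)$ and $B(\eta,2n\delta)\subset\K$. Put
\[
k(x)=k_{\eta,\delta}(x)=\eta\cdot x+\delta\sum_b|x^b|.
\]
Let $\psi\in H^2_{\rm loc}$ and $(H-z)\psi=F$. Suppose $k\le\rho_\psi$ near $\theta\in\Sp$ and $k(\theta)=\rho_\psi(\theta)<\rho_F(\theta)$. Let $a=a(\theta)$ and $\tilde\eta=\eta+\delta\sum_{b\not\le a}\theta^b/|\theta^b|$. Then there are $\tau\in\F^a(\K)$ and $\beta\in\C$ with
\[
\tilde\eta_a=(\Im\beta)\theta,\qquad\beta^2=z-\tau.
\]
\end{lemma}

\begin{proof}
Suppose not. Then \eqref{eq:N} holds for $Y=X_a\cap\theta^\perp$ and for small compact neighbourhoods $\K_1$ of $\tilde\eta$ and $D$ of $z$. Indeed, $\pi\zeta=0$ means $\zeta\in\C\theta$, and the set $\F^a(\K)$ is closed and bounded below, so that the $\zeta$'s in \eqref{eq:N} remain bounded.

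The function $h_0(x)=\eta\cdot x+\delta\sum_{b\not\le a}|x^b|$ is convex, homogeneous, and smooth near $\theta$. We have $\nabla h_0(\theta)=\tilde\eta$, and the term $b=\amax$ gives $h_0''(\theta)\ge\delta\pi$. Let $\Lambda$ be large, let $0<s\le\Lambda^{-2}$, and let $t$ be large depending on $\Lambda$ and $s$. On $B(t\theta,4st)$ put
\[
f(x)=\delta G^a_t(x)+h_0(x)-\frac{|x-t\theta|^2}{\Lambda^2t}.
\]
Until $\Lambda$ is fixed, all constants are independent of $\Lambda$, $s$ and $t$.

Let $x_0\in B(t\theta,3st)$ and $L=\Lambda\sqrt t$. Let $h$ be the quadratic polynomial with Hessian $t^{-1}h_0''(\theta)$ which agrees with $f-\delta G^a_t$ to first order at $x_0$. On $B(x_0,2L)$
\[
|f-\delta G_t^a-h|\le C(s+\Lambda^{-2})L^2/t\le C,\qquad|\nabla h-\tilde\eta|\le Cs+CL/t.
\]
On this ball we also have $m_t(x^a)\ge ct^{-1/2}$, and $H-H_a=c_0+O(\Lambda t^{-1/2-2\epsilon})$ with a constant $c_0=o(1)$. Lemma \ref{lem:ball}, with $\lambda$ a small multiple of $t^{-1/2}$, therefore gives
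\begin{equation}\label{eq:loc}
t^{-1/2}\|\e^fw\|\le C\|\e^f(H-z)w\|
\end{equation}
for $w$ supported in $B(x_0,L)$. Now let $w$ be supported in $B(t\theta,2st)$, and use a partition of unity at scale $L$. By \eqref{eq:grad} the commutators add to the right of \eqref{eq:loc} at most
\[
C\Lambda^{-1}t^{-1/2}\big(\|\e^fw\|+\|\e^f(H-z)w\|\big).
\]
We fix $\Lambda$ so large that the first term is absorbed. Then \eqref{eq:loc} holds for all such $w$.

Next fix $s$ so small that $k\le\rho_\psi$ and $k<\rho_F$ on the closure of $B(\theta,3s)$. Then
\[
\|\e^k\psi\|_{B(t\theta,3st)}\le\e^{o(t)},\qquad\|\e^kF\|_{B(t\theta,3st)}\le\e^{-ct}.
\]
Take $w=\chi\psi$, where $\chi$ has bounded derivatives, is supported in $B(t\theta,2st)$ and equals $1$ on $B(t\theta,st)$. By \eqref{eq:phi} we have $f\le k$, and $f\le k-s^2\Lambda^{-2}t$ on the support of $\nabla\chi$. So \eqref{eq:loc} and \eqref{eq:grad} give
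\[
\|\e^f\psi\|_{B(t\theta,st)}\le\e^{-3c_1t}
\]
for some $c_1>0$ and all large $t$. Since $f(t\theta)=tk(\theta)$ and $\nabla f$ is bounded, there is $s'\in(0,s)$ with $f\ge(k(\theta)+c_1)|x|-2c_1t$ on $B(t\theta,s't)$. Hence
\[
\|\e^{(k(\theta)+c_1)|x|}\psi\|_{B(t\theta,s't)}\le\e^{-c_1t}.
\]
Summing over integers $t$ we get $\rho_\psi(\theta)\ge k(\theta)+c_1$, a contradiction.
\end{proof}

\subsection{Boundary points}
In order to exclude Jordan chains later, we consider pairs $\psi_0,\psi_1\in H^2_{\rm loc}$ with
\begin{equation}\label{eq:pair}
(H-z)\psi_0=0,\qquad(H-z)\psi_1=\psi_0,\qquad z\in\C,
\end{equation}
and put $\rho=\min(\rho_{\psi_0},\rho_{\psi_1})$. Ordinary solutions correspond to $\psi_0=0$. For closed $\Gamma\subset\Sp$ the set
\[
\Omega_\Gamma=\{\eta\,|\,\eta\cdot\theta<\rho(\theta)\text{ for all }\theta\in\Gamma\}
\]
is open and convex. For $\eta\in\partial\Omega_\Gamma$ the \emph{contact set}
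\[
\Theta(\eta)=\{\theta\in\Gamma\,|\,\eta\cdot\theta=\rho(\theta)\}
\]
is non-empty and consists of outer normals at $\eta$. Interiors of subsets of $\Sp$ are taken relative to $\Sp$.

\begin{prop}\label{prop:bdry}
Let $\eta\in\partial\Omega_\Gamma$ be generic, with $\Theta(\eta)\subset\operatorname{int}\Gamma$. Let $\K$ be a compact neighbourhood of $\eta$ consisting of generic points. Then there are $a\ne\amax$, $\theta\in\Theta(\eta)\cap X_a$, $\tau\in\F^a(\K)$ and $\beta\in\C$ with
\[
\eta_a=(\Im\beta)\theta,\qquad\beta^2=z-\tau.
\]
In particular $\theta=\pm\eta_a/|\eta_a|$. If $z$ is real, then $|\eta_a|^2+z=\tau$.
\end{prop}

\begin{proof}
Fix $\eta^*\in\Omega_\Gamma$ and let $\eta(s)=(1-s)\eta^*+s\eta$. For small $\delta$, the set of $s\in[0,1]$ with $k_{\eta(s),\delta}<\rho$ on $\Gamma$ is an interval $[0,s_\delta)$. Since $\eta(s)\in\Omega_\Gamma$ for $s<1$, we have $s_\delta\to1$ as $\delta\to0$. The function $k=k_{\eta(s_\delta),\delta}$ satisfies $k\le\rho$ on $\Gamma$, with equality at some $\theta_\delta$. By lower semicontinuity all limit points of $\theta_\delta$ lie in $\Theta(\eta)$. Thus $\theta_\delta\in\operatorname{int}\Gamma$ for small $\delta$.

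If $\rho_{\psi_0}(\theta_\delta)=k(\theta_\delta)$ we apply Lemma \ref{lem:touch} to $\psi_0$, with $F=0$. Otherwise we apply it to $\psi_1$, with $F=\psi_0$. We obtain $\tau_\delta$ and $\beta_\delta$. They are bounded, because $\Im\beta_\delta$ is bounded and $\tau_\delta$ is bounded below. Pass to a subsequence along which $a(\theta_\delta)$ is constant and $\theta_\delta,\tau_\delta,\beta_\delta$ converge. The limits have the stated properties.

Finally $\Im\beta\ne0$, since $\eta_a\neq0$. So if $z$ is real, then $\beta$ is purely imaginary.
\end{proof}

\section{Proof of Proposition \ref{prop:ind}}\label{sec:close}

It remains to prove \eqref{eq:B} and the assertion about $\F(\K)$.

\subsection{Solutions with one-sided decay}

\begin{lemma}\label{lem:zero}
Suppose \eqref{eq:pair} holds and $\Omega=\Omega(\psi_0)\cap\Omega(\psi_1)\ne\emptyset$. Then $0\in\Omega$, $\psi_1\in H^2$ and $\psi_0=0$. Moreover
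\begin{equation}\label{eq:tube}
B\big(\eta/2,\dist(\eta,\Z)/8\big)\subset\Omega\quad\text{for all }\eta\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:bdry} with $\Gamma=\Sp$, each generic $\eta\in\partial\Omega$ has an outer normal $\pm\eta_a/|\eta_a|$ for some $a\ne\amax$. Suppose that two points $\eta,\eta'$ have such normals with the minus sign and the same $a$. Then $\eta_a\cdot\eta_a'\ge|\eta_a|^2$ and $\eta_a\cdot\eta'_a\ge|\eta'_a|^2$, whence $\eta_a=\eta_a'$. So the minus sign occurs only on finitely many affine subspaces, of codimension at least two by \eqref{eq:dim}.

Choose $\eta^*\in\Omega$ such that the segment $\{s\eta^*\,|\,0<s\le1\}$ avoids these subspaces and $\Z$. If $s\eta^*\in\partial\Omega$ with $0<s<1$, there is an outer normal $\theta$ at this point with $\theta\cdot\eta^*>0$. But $\eta^*\in\Omega$ requires $\theta\cdot\eta^*<s\,\theta\cdot\eta^*$. So the segment lies in $\Omega$, and $0\in\overline\Omega$. It follows that the minus sign never occurs.

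Let $\eta\in\Omega$ and $c=\dist(\eta,\Z)$. Then $\eta/2\in\Omega$. Suppose that a point $\tilde\eta\in\partial\Omega$ closest to $\eta/2$ is at distance $l<c/8$ from it. Then $\dist(\tilde\eta,\Z)>c/4$. The outer normal at $\tilde\eta$ is unique and parallel to $\tilde\eta-\eta/2$, and it has the form $\theta=\tilde\eta_a/|\tilde\eta_a|$. Since $X^a\subset\Z$,
\[
l=\theta\cdot(\tilde\eta-\eta/2)\ge\tfrac12\theta\cdot\tilde\eta=\tfrac12\dist(\tilde\eta,X^a)>c/8.
\]
This contradiction proves \eqref{eq:tube}.

By \eqref{eq:tube}, the open convex cone $\bigcup_{s>0}s\Omega$ contains with each point $y$ the ball $B(y,\dist(y,\Z)/4)$. Its intersection with the connected set $X\setminus\Z$ is therefore both open and closed in that set. So the cone contains $X\setminus\Z$, and by convexity it equals $X$. This means that $0\in\Omega$.

Hence $\psi_0,\psi_1\in H^2$, by \eqref{eq:reg}. If $\psi_0\neq0$ then $z$ is real, and $\|\psi_0\|^2=\inp{\psi_0,(H-z)\psi_1}=0$, which is absurd.
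\end{proof}

\subsection{The poles are simple}

\begin{lemma}\label{lem:pole}
Let $\eta_0$ be generic, $z_0\in\C$ and $\delta_1,R_1>0$. For $z$ near $z_0$ and $w\in H^2_{\rm c}$
\begin{equation}\label{eq:pole}
|z-z_0|\,\|w\|_{B_{R_1}}\le C\|\e^{\eta_0\cdot x+\delta_1|x|}(H-z)w\|.
\end{equation}
If $z_0\notin\F(\{\eta_0\})$, the factor $|z-z_0|$ can be omitted.
\end{lemma}

\begin{proof}
For small $\delta\le\delta_1/n$ put $g_\delta=\eta_0\cdot x+\delta G_1$ and
\[
\mathcal N_\delta=\{u\in H^2_{\rm loc}\,|\,(H-z_0)u=0,\ \e^{g_\delta}u\in L^2\}.
\]
By \eqref{eq:A}, $\|m_1\e^{g_\delta}u\|\le C\|u\|_{B_R}$ on $\mathcal N_\delta$. Together with \eqref{eq:reg} and Rellich's theorem this shows that $\mathcal N_\delta$ has finite dimension. These spaces decrease as $\delta$ increases, so we can fix $\delta'<\delta$ with $\mathcal N_{\delta'}=\mathcal N_\delta=:\mathcal N$. Put $g=g_\delta$. Every solution of $(H-z_0)u=0$ with $m_1\e^gu\in L^2$ then lies in $\mathcal N$. Take $R\ge R_1$ such that \eqref{eq:A} holds for $g$ and for $|z-z_0|\le1$. Then $\|\cdot\|_{B_R}$ is a norm on $\mathcal N$.

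If \eqref{eq:pole} fails, there are $z_j\to z_0$, $z_j\neq z_0$, and $w_j\in H^2_{\rm c}$ with
\[
\|w_j\|_{B_R}=1,\qquad\|\e^g(H-z_j)w_j\|=o(|z_j-z_0|).
\]
Write $w_j=u_j+v_j$, where $u_j\in\mathcal N$ and $v_j$ is orthogonal to $\mathcal N$ in $L^2(B_R)$. Then $\|\e^gu_j\|$ is bounded, and
\[
(H-z_j)v_j=(z_j-z_0)u_j+(H-z_j)w_j.
\]
Put $b_j=\|v_j\|_{B_R}+|z_j-z_0|$. By \eqref{eq:A} the functions $m_1\e^gv_j/b_j$ are bounded in $L^2$. By \eqref{eq:reg} we may pass to a subsequence along which $v_j/b_j\to v$ in $L^2_{\rm loc}$ and weakly in $H^2_{\rm loc}$, $u_j\to u\in\mathcal N$, and $(z_j-z_0)/b_j\to c$. In the limit
\[
(H-z_0)v=cu,\qquad m_1\e^gv\in L^2,\qquad\|v\|_{B_R}+|c|=1.
\]
Since $\eta_0\in\Omega(u)\cap\Omega(v)$, Lemma \ref{lem:zero} gives $cu=0$. So $v\in\mathcal N$, and by orthogonality $v=0$ on $B_R$. Thus $|c|=1$, $u=0$ and $b_j\to0$. This contradicts $\|w_j\|_{B_R}=1$.

If $z_0\notin\F(\{\eta_0\})$, then $\mathcal N=\{0\}$ by Lemma \ref{lem:zero}. Suppose $z_j\to z_0$, $\|w_j\|_{B_R}=1$ and $\|\e^g(H-z_j)w_j\|\to0$. By \eqref{eq:A} and \eqref{eq:reg} a subsequence of $w_j$ converges locally to a non-zero element of $\mathcal N$, which is impossible.
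\end{proof}

\subsection{Completion of the induction}
For $|\eta-\eta_0|\le\delta/8$ and all $t\ge1$, \eqref{eq:phi} gives
\[
\eta\cdot x+\delta G_t\ge\eta_0\cdot x+\delta|x|/8-C.
\]
So \eqref{eq:B} follows from Lemma \ref{lem:pole} and a finite covering of $\K\times D$.

Suppose that $z_j\in\F(\K)$, $z_j\ne z_0$ and $z_j\to z_0$. Choose eigenfunctions $u_j$ and points $\eta_j\in\Omega(u_j)\cap\K$. We may assume $\eta_j\to2\eta_0$, where $\eta_0$ is generic. By \eqref{eq:tube} there is $\delta_1>0$ with $\e^{\eta_0\cdot x+\delta_1|x|}u_j\in L^2$ for all large $j$. Let $R_1$ be the radius in \eqref{eq:A} for the point $\eta_0$, a small $\delta\le\delta_1/n$ and $|z-z_0|\le1$. For large $j$, \eqref{eq:pole} gives $u_j=0$ on $B_{R_1}$, and then \eqref{eq:A} gives $u_j=0$. This contradiction completes the proof of Proposition \ref{prop:ind}. All results of Sections \ref{sec:carleman}--\ref{sec:close} now hold unconditionally.

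\section{Proof of Theorems \ref{thm:main} and \ref{thm:lower}}

\subsection{Absence of super-exponential decay}\label{subsec:super}
We first show that $\Omega\ne X$, by a commutator argument in the manner of \cite{FHHH,HS1}. Suppose $\Omega=X$. Fix a generic $\eta$, and take $\delta$ so small that $g=\eta\cdot x+\delta G_1$ satisfies $|(\nabla g)^b|\ge c>0$ for all $b\ne\amin$. Let $V^i=\sum_bV_b^i$ and $u=\e^{\sigma g}\psi\in H^2$. Then $(P_1+\i P_2)u=-V^2u$, where
\[
P_1=p^2-\sigma^2|\nabla g|^2+V^1-E,\qquad P_2=\sigma(\nabla g\cdot p+p\cdot\nabla g).
\]
Therefore $\|V^2u\|^2\ge\inp{u,\i[P_1,P_2]u}$, and as a form
\[
\i[P_1,P_2]=4\sigma\,p\cdot g''p+4\sigma^3\,\nabla g\cdot g''\nabla g-\sigma\Delta^2g-2\sigma\nabla g\cdot\nabla V^1.
\]
Put $m^b=\inp{x^b}^{-(1+\epsilon)/2}$. We have $\xi\cdot g''\xi\ge c\sum_b(m^b)^2|\xi^b|^2$, and the last two terms are bounded by $C\sigma\sum_b(m^b)^2$. Here and below $b\neq\amin$. Our assumptions also give $\|V^2_bu\|\le C(\|m^bp^bu\|+\|m^bu\|)$. Altogether
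\[
\sum_b\big((c\sigma-C)\|m^bp^bu\|^2+(c\sigma^3-C\sigma-C)\|m^bu\|^2\big)\le0.
\]
For large $\sigma$ this forces $\psi=0$.

\subsection{Proof of Theorem \ref{thm:main}}
Apply Proposition \ref{prop:bdry} with $\psi_0=0$, $\psi_1=\psi$ and $\Gamma=\Sp$. Since $\eta\cdot\theta=\rho(\theta)>0$, the sign is positive, and we obtain \eqref{eq:main1} and \eqref{eq:main2}. The finiteness assertion holds because $\F^a(\K)$ has no accumulation point.

We prove the inclusion $\Omega\subset\{|\eta|^2<-E\}$ by induction on $\dim X$. Let $\Gamma$, $\eta$, $\K$, $a$ and $\tau$ be as in Proposition \ref{prop:bdry}, with $z=E$. There are $\eta'\in\K$ and an eigenfunction $u$ of $H^a$ with eigenvalue $\tau$ such that $(\eta')^a\in\Omega(u)$. By Lemma \ref{lem:zero}, $u$ has a positive critical decay rate. So $|(\eta')^a|^2\le-\tau$ by the inductive hypothesis. (This is trivial if $a=\amin$.) Add $|\eta_a|^2=\tau-E$ and let $\K$ shrink to $\eta$. We find that
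\begin{equation}\label{eq:ballbd}
|\eta|^2\le-E\quad\text{for all generic }\eta\in\partial\Omega_\Gamma\text{ with }\Theta(\eta)\subset\operatorname{int}\Gamma.
\end{equation}
For $\Gamma=\Sp$ it follows by density that $\partial\Omega\subset\{|\eta|^2\le-E\}$. The set $\Omega$ is convex, $\Omega\neq X$ by Subsection \ref{subsec:super}, and $\dim X\ge2$. Hence $\Omega$ is bounded and lies in $\{|\eta|^2<-E\}$. In particular $E<0$.

\subsection{Proof of Theorem \ref{thm:lower}}
Since $s\eta\in\Omega$ for $0\le s<1$, the upper limit is at most $0$.

Given $c>0$, choose a generic $\eta'\notin\Omega$ near $\eta$ and a small $\delta$, such that $g=\eta'\cdot x+\delta G_1\le\eta\cdot x+c|x|$. Suppose $\|\e^g\psi\|_{A_R}\le1$ along a sequence $R\to\infty$. Apply \eqref{eq:A} to $\chi_R\psi$, where $\chi_R$ drops from $1$ to $0$ in the middle third of $A_R$. By \eqref{eq:grad} the right-hand side stays bounded. So $m_1\e^g\psi\in L^2$, and $\eta'\in\Omega$, a contradiction. Hence $\|\e^{\eta\cdot x}\psi\|_{A_R}\ge\e^{-c(R+1)}$ for all large $R$.

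If $\theta$ is the only outer normal at $\eta$, then $\eta\cdot\omega<\rho(\omega)$ for all $\omega\in\Sp\setminus\mathcal C$. So the contribution of $A_R\setminus\mathcal C$ is exponentially small.

\section{Proof of Theorem \ref{thm:mol}}

Each $X_a$ with $a\neq\amax$ is described by a non-empty set $J$ of electrons and a partition of $J$ into blocks. It is defined by $x_i=0$ for $i\notin J$, and $x_i=x_j$ for $i,j$ in the same block. The operator $H^a$ is the tensor sum of $H_{N-|J|}$ and the internal Hamiltonians of the blocks.

The internal Hamiltonian of a block of two or more electrons is non-negative. It has no eigenvalues, since by the virial theorem \cite{We} an eigenvalue of a homogeneous Coulomb Hamiltonian equals minus the expected kinetic energy. A tensor sum with such a term has no eigenvalues either. So in Theorem \ref{thm:main} all blocks are singletons. That is, $\eta_a=\eta_J:=(1_J(i)\eta_i)_i$, and $\tau$ is an eigenvalue of $H_{N-|J|}$.

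Let $\mu$ be the Minkowski functional of $\Omega$. At a generic point where $\mu$ is differentiable, Theorem \ref{thm:main} and Euler's relation give
\begin{equation}\label{eq:mink}
\nabla(\mu^2)(\eta)=\frac{2\eta_J}{\tau-E}
\end{equation}
for some such pair $(J,\tau)$. The right-hand side is orthogonal to the infinitesimal rotations of each $\eta_i$. Since $\mu$ is Lipschitz and \eqref{eq:mink} holds almost everywhere, $\mu$ is invariant under $SO(3)^N$. We may therefore write
\[
\mu(\eta)^2=P(|\eta_1|^2,\dots,|\eta_N|^2).
\]
The function $P$ is continuous and homogeneous of degree one, and almost everywhere $\nabla P$ is one of the countably many vectors $1_J/(\tau-E)$.

On $(0,\infty)^N$ the function $P$ is the composition of the convex function $\mu^2$ with a smooth map, so it is locally semiconvex. Its distributional Hessian is thus a measure with non-negative singular part. The absolutely continuous part is the approximate derivative of $\nabla P$. It vanishes almost everywhere on each level set of $\nabla P$, and hence almost everywhere. So $P$ is convex.

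Consequently $P$ is the supremum of those functions $\sum_{i\in J}s_i/(\tau-E)$ which are tangent to it somewhere in $(0,\infty)^N$. For a given $J$ at most one $\tau$ occurs, since the function with a larger $\tau$ lies strictly below the other one. As $\Omega=\{\mu<1\}$, the theorem follows.

\section{Proof of Theorem \ref{thm:three}}

In this section $a,b\in\{1,2,3\}$. The set $\Z$ is the union of the spaces $X_a$ and $X^a$, so every tensor of rank two is generic. Put
\[
\kappa=\sqrt{-E},\qquad\alpha_a=\min\big(\kappa,\min_{\Sp\cap X_a}\rho\big)>0,\qquad\beta_a=(\kappa^2-\alpha_a^2)^{1/2},
\]
and define
\[
h_a(x)=h_{a,\alpha_a^2+E}(x)=\min_{y\in X_a}\big(\alpha_a|y|+\kappa|x-y|\big),\qquad\rho_*=\min_ah_a.
\]
Note that $h_a$ is the support function of $\{|\eta|\le\kappa,\ |\eta_a|\le\alpha_a\}$. The functions $h_a$ and $\rho_*$ have Lipschitz constant $\kappa$ and are at most $\kappa|x|$.

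\subsection{The bound $\rho\ge\rho_*$}
This is Agmon's argument \cite{Ag}. Let $0<s<1$. On each $X_a$ we have $\rho_*\le\rho$. So $\e^{s\rho_*}\psi\in L^2(U)$, where $U$ is the union of a conic neighbourhood of $\bigcup_aX_a$ and a ball. We take the ball so large that $|V|\le\frac12(1-s^2)\kappa^2$ outside $U$. Use \eqref{eq:agmon} with $w=\psi$ and the bounded weights $f=\min(s\rho_*,j)$. For $u=\e^f\psi$ we get
\[
\|\nabla u\|^2+\tfrac12(1-s^2)\kappa^2\|u\|^2\le\|Vu\|\,\|u\|_U\le C\|u\|_{H^1}\|u\|_U.
\]
Letting $j\to\infty$ gives $\e^{s\rho_*}\psi\in L^2$. Hence $\rho\ge\rho_*$.

\subsection{Active channels}
By invariance under $O(\nu)$, the function $h_b$ is equal to a constant $c_{ab}\le\kappa$ on $\Sp\cap X_a$. If $b\neq a$ and $\alpha_b<\kappa$, then $c_{ab}>\alpha_b$. Call $a$ \emph{active} if $\alpha_a<c_{ab}$ for both $b\ne a$. In that case $\rho_*=h_a<\kappa|x|$ near $\Sp\cap X_a$.

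Suppose $a$ is not active and $\alpha_a<\kappa$. Then $c_{ab}\le\alpha_a$ for some $b\neq a$. It follows that $\alpha_b<\alpha_a$ and, by the Lipschitz bound, that $h_b\le h_a$. So $\rho_*$ does not change if we replace $h_a$ by $\kappa|x|$ for all inactive $a$. For these we put $\tau_a=0$, and for active $a$ we put $\tau_a=\alpha_a^2+E$. It remains to prove that the latter numbers are eigenvalues and that $\rho\le\rho_*$.

\begin{lemma}\label{lem:cyl}
Let $\Gamma\subset\Sp$ be closed and disjoint from $X_b$ for $b\ne a$. Let $\eta\in\partial\Omega_\Gamma$ be generic, with $\Theta(\eta)\subset\operatorname{int}\Gamma$ and $\eta/|\eta|\notin\Gamma$. Then $|\eta_a|^2+E$ is an eigenvalue of $H^a$. Moreover, every $\eta'$ near $\eta$ with $|\eta_a'|=|\eta_a|$ satisfies
\[
\rho(\eta'_a/|\eta_a'|)=|\eta_a|,\qquad|\eta'|\le\kappa.
\]
\end{lemma}

\begin{proof}
By lower semicontinuity, the hypotheses also hold at all $\eta'\in\partial\Omega_\Gamma$ near $\eta$. At these points Proposition \ref{prop:bdry} leaves only one possibility: $\eta_a'/|\eta_a'|\in\Theta(\eta')$, and $|\eta'_a|^2+E$ belongs to a fixed finite set of eigenvalues of $H^a$. So $|\eta'_a|=|\eta_a|$ on $\partial\Omega_\Gamma$ near $\eta$.

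Since $\Omega_\Gamma$ is open, convex and contains $0$, every ray from $0$ close to the ray through $\eta$ meets $\partial\Omega_\Gamma$ near $\eta$. Hence all $\eta'$ near $\eta$ with $|\eta_a'|=|\eta_a|$ lie in $\partial\Omega_\Gamma$. The last inequality is \eqref{eq:ballbd}.
\end{proof}

Let $a$ be active. The set $M=\{\omega\in\Sp\cap X_a\,|\,\rho(\omega)=\alpha_a\}$ is closed and non-empty. For $\omega\in M$ choose a generic $\eta=\alpha_a\omega+\eta^a$ with $0<|\eta^a|<\beta_a$. Let $\Gamma$ be a small closed neighbourhood of $\omega$. On $\Gamma$ we have $\eta\cdot x\le h_a\le\rho$, and the first inequality is strict except at $\omega$. So $\eta\in\partial\Omega_\Gamma$ and $\Theta(\eta)=\{\omega\}$. By Lemma \ref{lem:cyl}, $\tau_a$ is an eigenvalue of $H^a$ and $M$ is open in $\Sp\cap X_a$. This sphere is connected, so
\begin{equation}\label{eq:axis}
\rho=\alpha_a\quad\text{on }\Sp\cap X_a.
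\end{equation}

\subsection{The bound $\rho\le\rho_*$}
For active $a$ let $U_a$ be the interior of $\{\rho_*=h_a<\kappa|x|\}$. Let
\[
U_0=\{x\neq0\,|\,\kappa|x_a|<\alpha_a|x|\text{ for all active }a\}.
\]
The union of these open cones is dense. Since $\rho$ is lower semicontinuous and $\rho_*$ is continuous, it suffices to prove $\rho(\theta)\le\rho_*(\theta)$ for unit vectors $\theta$ of rank two in this union.

Let $\theta\in U_0$. The inequality $\rho\ge\rho_*$ shows that $\Omega$ contains all $\eta$ with $|\eta|<\kappa$ and $|\eta_a|<\alpha_a$ for active $a$. By Theorem \ref{thm:main}, $\Omega\subset B_\kappa$. So $\Omega$ coincides with $B_\kappa$ near $\kappa\theta$, and the non-empty contact set at $\kappa\theta$ must be $\{\theta\}$. Thus $\rho(\theta)=\kappa=\rho_*(\theta)$.

Now let $\theta\in U_a$, and suppose that $\rho(\theta)>h_a(\theta)$. Put
\[
\omega=\theta_a/|\theta_a|,\qquad e=\theta^a/|\theta^a|,\qquad\eta=\nabla h_a(\theta)=\alpha_a\omega+\beta_ae.
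\]
Then $\eta$ has rank two and $|\eta|=\kappa$. On $\Sp$ we have $\eta\cdot x\le h_a(x)$, with equality exactly on the arc from $\omega$ to $\eta/\kappa$. The point $\theta$ lies in the interior of this arc. Let $\gamma$ be the part of the arc from $\omega$ to $\theta$. Apart from $\omega$ it consists of tensors of rank two.

We claim that $\gamma\subset U_a$. Near $\theta$, for $0\le s<|\theta^a|/\beta_a$, consider the map $T_sx=x-s\nabla h_a(x)$. It lowers $|x_a|$ by $s\alpha_a$ and $|x^a|$ by $s\beta_a$, keeping their directions. So it is an open map, it preserves the region $h_a<\kappa|x|$, and
\[
\rho_*(T_sx)\ge\rho_*(x)-s\kappa^2=h_a(x)-s\kappa^2=h_a(T_sx).
\]
Hence $T_s\theta\in U_a$. The directions of these points fill $\gamma\setminus\{\omega\}$, and $\omega\in U_a$ because $a$ is active. This proves the claim.

Let $\Gamma$ be the set of points of $\Sp$ within a small distance of $\gamma$. Then $\Gamma\subset U_a$, and $\Gamma$ avoids $\eta/\kappa$ and the spaces $X_b$, $b\ne a$. We have $\eta\cdot x\le h_a\le\rho$ on $\Gamma$, with equality at $\omega$ by \eqref{eq:axis}. So $\eta\in\partial\Omega_\Gamma$. By assumption $\rho>h_a$ near $\theta$, and therefore $\Theta(\eta)\subset\gamma\subset\operatorname{int}\Gamma$. Lemma \ref{lem:cyl} now gives
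\[
|\alpha_a\omega+(\beta_a+s)e|\le\kappa\quad\text{for small }s>0,
\]
which is false. Hence $\rho(\theta)\le\rho_*(\theta)$, and Theorem \ref{thm:three} is proved.

\end{document}
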